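\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\smallskip\noindent{\em Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\title{Spin-$\frac12$ $XX$ chain with correlated disorder:\\
exact low--frequency $zz$ dynamics\\ and a proof of Mott's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine rigorously the low--frequency asymptotics of the ground--state
$zz$ dynamic structure factor of the random spin-$\frac12$ $XX$ chain, with
transverse fields that are either tied to the adjacent couplings or
independent of them. The result holds at any fixed strength of disorder and
uniformly in the wave vector. The same argument proves Mott's law
$\omega^2\ln^2\omega$, with its exact coefficient, for the conductivity of
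the associated fermion chain and of the one--dimensional Anderson model.
\end{abstract}

The transverse dynamics of the spin-$\frac12$ $XX$ chain with correlated
disorder has been studied numerically \cite{DK,DK2}, while the exact
solution of this model covers its thermodynamics only \cite{DR}. We write
the Hamiltonian as
\begin{equation}\label{H}
H=\sum_n\Omega_ns^z_n+\sum_nJ_n\left(s^x_ns^x_{n+1}+s^y_ns^y_{n+1}\right),
\qquad
\Omega_n=v_n+\frac a2\left(J_{n-1}+J_n\right).
\end{equation}
Here $(J_n)$ and $(v_n)$ are two independent sequences of bounded,
independent, identically distributed variables, and $|J_n|$ is bounded away
from zero. We assume one of the following.
\begin{itemize}
\item[(C)] $v_n$ is constant, $|a|>1$, and $J_n$ has a probability density
of bounded variation.
\item[(N)] $v_n$ has a probability density of bounded variation.
\end{itemize}
Case (C) with $v_n=\overline\Omega-a\overline J$ is the correlated model.
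Case (N) with $a=0$ is the non--correlated one, and it becomes the Anderson
model if $J_n$ is constant. All three ensembles of Ref.~\cite{DK} are
included.

Our subject is the zero--temperature structure factor of the infinite chain,
\[
\overline{S_{zz}(\kappa,\omega)}=\int dt\,e^{i\omega t}\sum_ne^{i\kappa n}\,
\E\left[\langle s^z_0(t)s^z_n\rangle-\langle s^z_0\rangle\langle s^z_n\rangle\right],
\]
where both the bar and $\E$ denote the average over disorder. The
Jordan--Wigner transformation turns (\ref{H}) into free fermions with the
one--particle matrix
\[
h_{nn}=\Omega_n,\qquad h_{n,n+1}=h_{n+1,n}=b_n\equiv J_n/2
\]
and Fermi energy $0$. Any other Fermi energy is reached by shifting $v_n$.
Let $h_\Lambda$ be the restriction of $h$ to a finite interval $\Lambda$, let
$(E_\alpha,\psi_\alpha)$ be its real normalized eigenpairs, and let $\hat n$
be the position operator. Put
\begin{equation}\label{mu}
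\mu_f=\lim_{|\Lambda|\to\infty}\frac1{|\Lambda|}\,\E\sum_{\alpha,\beta}
|\langle\psi_\alpha,f\psi_\beta\rangle|^2\,\delta_{(E_\alpha,E_\beta)} .
\end{equation}
For $f=e^{i\kappa\hat n}$ and $f=i[h,\hat n]$ this weak limit exists because
the moments converge. We call these two measures $\mu_\kappa$ and
$\mu_{\rm v}$. With ${\cal T}_\omega=\{E<0<E',\ E'-E\le\omega\}$, Wick's
theorem and the Kubo formula for the real part $\sigma$ of the conductivity
read
\begin{equation}\label{def}
\int_0^\omega\overline{S_{zz}(\kappa,\omega')}\,d\omega'
=2\pi\mu_\kappa({\cal T}_\omega),
\qquad
\int_0^\omega\sigma(\omega')\,d\omega'
=\pi\int_{{\cal T}_\omega}\frac{d\mu_{\rm v}}{E'-E}.
\end{equation}
The left sides are understood as measures. The second one is the
conductivity measure of Ref.~\cite{KLM}.

Derzhko and Krokhmalskii \cite{DK} observed that the computed profiles of
$\overline{S_{zz}}$ follow the changes in the density of states, and they
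pointed to the connection with conductivity. For the latter, Mott
\cite{Mott} predicted $\sigma\propto\omega^2\ln^2\omega$ in one dimension by
considering resonant pairs of localized states. Berezinskii \cite{Ber}
derived this law diagrammatically for weak disorder, and Gor'kov, Dorokhov
and Prigara \cite{GDP} found the density response in the same limit. Mott's
argument was made quantitative, though not rigorous, in
Refs.~\cite{KLP,ISOF}. The best rigorous result known to us is the upper
bound of Klein, Lenoble and M\"uller \cite{KLM} for the Anderson model. In
one dimension it reads
$\omega^{-1}\int_0^\omega\sigma\le C\omega^2|\ln\omega|^3$. We know of no
proof of Mott's exponent, nor of any lower bound of this type. In the present
paper we obtain the exact asymptotics of both quantities in (\ref{def}).

The constants in the result are properties of a single energy. If
$h\phi=E\phi$, the vectors
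$\Phi_n=\bigl(\phi(n),\,b_{n-1}[\phi(n-1)+a\phi(n)]\bigr)^{\rm T}$ obey
$\Phi_{n+1}=T_n\Phi_n$ with
\[
T_n=\begin{pmatrix}-a&-1/b_n\\(1-a^2)b_n&-a\end{pmatrix}
\begin{pmatrix}1&0\\v_n-E&1\end{pmatrix}\in SL_2(\mathbb R).
\]
These matrices are independent even when the disorder is correlated. At
$E=0$, let $\gamma$ and $B$ be the limits of $n^{-1}$ times the mean and the
variance of $\ln\|T_n\cdots T_1\ell\|$, where $\ell$ is a unit vector. Both
are positive. We also show below that, as $\Lambda=[-k,k]$ grows, the measure
\begin{equation}\label{rho}
\E\sum_\alpha\psi_\alpha(0)^2\,
\Bigl|\sum_ne^{i\kappa n}\psi_\alpha(n)^2\Bigr|^2\delta_{E_\alpha}
\end{equation}
tends to a limit with a continuous density $\rho_\kappa(E)$. Thus
$\rho_0(E)$ is the density of states, and $\rho_\kappa(E)$ is the density of
states weighted by the squared form factor of the eigenfunctions. We write
$\rho=\rho_0(0)$, $\rho_\kappa=\rho_\kappa(0)$ and $\lambda=\ln(1/\omega)$.

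\head{Theorem.} {\em Assume {\rm(C)} or {\rm(N)}. As $\omega\to+0$,
\begin{equation}\label{S}
\int_0^\omega\overline{S_{zz}(\kappa,\omega')}\,d\omega'
=\frac{\pi\omega^2}{\gamma}\left[\rho\rho_\kappa
-\rho^2\cos\Bigl(\frac{\kappa\lambda}{\gamma}\Bigr)
\exp\Bigl(-\frac{B\kappa^2\lambda}{2\gamma^3}\Bigr)+o(1)\right]
\end{equation}
uniformly in $|\kappa|\le\pi$, and
\begin{equation}\label{M}
\frac1\omega\int_0^\omega\sigma(\omega')\,d\omega'
=\left[\frac{\pi\rho^2}{6\gamma^3}+o(1)\right]\omega^2\ln^2\frac1\omega .
\end{equation}}

Eq.~(\ref{M}) is the integrated form of
$\sigma\simeq\frac\pi2\rho^2\gamma^{-3}\omega^2\ln^2\omega$. The two terms
in (\ref{S}) have the form found for weak disorder, where $B=\gamma$, in
Refs.~\cite{GDP,ISOF}. What is new is the proof, together with its validity
at arbitrary strength of disorder and for correlated disorder.

The proof follows Mott's picture. An exact partition of unity assigns two
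sites $x<y$ to each pair of states. Two random variables near these sites
tune the two levels, and the remaining tunnelling amplitude is an entry of a
product of the matrices $T_n$. Below, $C$ and $c$ are positive constants
independent of $\Lambda$, the sites, $\kappa$ and $\omega$. Energies lie in a
fixed bounded interval containing all the spectra, and vectors are extended
by zero. We use freely that the law of $h$ is invariant under translations
and reflection.

We begin with a form of spectral averaging \cite{KS,Weg} suited to both
cases. To each site we attach the {\em tuning variables}
\[
\theta_x^-=b_{x-1},\quad\theta^+_x=b_x\quad\mbox{in case (C)},
\qquad\theta^\pm_x=v_x\quad\mbox{in case (N)},
\]
and we denote their density by $p$. If $x\in\Lambda$ and $E$ is not an
eigenvalue of $h_{\Lambda\setminus x}$, there is a unique vector
$u=u^E_{\Lambda,x}$ with
\[
u(x)=1,\qquad(h_\Lambda-E)u=\xi\delta_x .
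\]
Here $\xi=v_x-E+\zeta^-_x+\zeta^+_x$, with $\zeta^-_x=b_{x-1}[a+u(x-1)]$ and
$\zeta^+_x=b_x[a+u(x+1)]$. Let $\theta=\theta^\pm_x$ and
$K=\partial h_\Lambda/\partial\theta$. Then
$\partial_\theta\xi=\langle u,Ku\rangle$. This equals $1$ in case (N) and
$a+2u(x\pm1)+au(x\pm1)^2$ in case (C), so $|\partial_\theta\xi|\ge c$.
In case (C) with $\theta=\theta^-_x$ we have explicitly
\begin{equation}\label{xi}
\xi=Y+a\theta-\frac{\theta^2}{X+a\theta},\qquad
X=v_{x-1}-E+\zeta^-_{x-1},\quad Y=v_x-E+\zeta^+_x .
\end{equation}
The quantities $X,Y$ do not depend on $\theta$, and the fraction is absent if
$x-1\notin\Lambda$. In both cases $\xi$ takes each value for at most two
$\theta$. Hence $\xi$ has a bounded density, and the measure on vectors
\[
\Pi^E_{\Lambda,x}=\sum_{\theta:\ \xi=0}
\frac{p(\theta)}{|\partial_\theta\xi|}\,\delta_u ,
\]
which depends on the remaining variables, has mass at most $C$.

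The eigenvalues are simple. When $\psi_\alpha(x)\ne0$ we have
$u^{E_\alpha}_{\Lambda,x}=\psi_\alpha/\psi_\alpha(x)$ and
$\partial_\theta E_\alpha=\psi_\alpha(x)^2\langle u,Ku\rangle$. Changing the
variable from $\theta$ to $E_\alpha$ gives, for $\Psi\ge0$,
\begin{equation}\label{KR}
\E_\theta\sum_\alpha\psi_\alpha(x)^2\,
\Psi\Bigl(E_\alpha,\frac{\psi_\alpha}{\psi_\alpha(x)}\Bigr)
=\int dE\int\Psi(E,u)\,\Pi^E_{\Lambda,x}(du),
\end{equation}
where $\E_\theta$ averages over $\theta$ alone. In particular,
\begin{equation}\label{W}
\E_\theta\langle\delta_x,\varphi(h_\Lambda)\delta_x\rangle\le C\int\varphi
\quad(\varphi\ge0),\qquad
\PP\{{\rm dist}(E,{\rm spec}\,h_\Lambda)\le\eta\}\le C|\Lambda|\eta .
\end{equation}

\head{Lemma 1.} {\em At each energy, the semigroup generated by the support
of $T_n$ leaves no finite set of lines invariant and contains a hyperbolic
matrix. There is $q\in(0,1)$ such that
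\[
\E|u^E_{\Lambda,x}(n)|^q\le Ce^{-c|n-x|},\qquad
\E\sum_\alpha|\psi_\alpha(x)\psi_\alpha(n)|\le Ce^{-c|n-x|}.
\]}

\pf On the slope $\zeta$ of a vector, $T_n$ acts by
$\zeta\mapsto ab_n-b_n^2/(ab_n+v_n-E+\zeta)$. For finite complex $\zeta$,
prescribing the image gives a nontrivial equation of degree at most two for
the tuning variable. So the law of the image has no atoms, while
$\infty\mapsto ab_n$. Thus no finite set of lines is invariant and no
non--real point is fixed. The semigroup is therefore irreducible and
unbounded, and so it contains a hyperbolic matrix.

By Furstenberg's theorem \cite{BL}, $n^{-1}\E\ln\|T_n\cdots T_1\ell\|$ tends
to a positive limit, uniformly in unit vectors $\ell$. We now argue as in
Ref.~\cite{CKM}. For some $n_0$ we have
$\E\ln\|T_{n_0}\cdots T_1\ell\|\ge1$ for all $\ell$ and all nearby energies.
Then $\E\|T_{n_0}\cdots T_1\ell\|^{-2q}\le1-2q+Cq^2<1$ for small
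$q\le\frac14$. Iteration and compactness in $E$ give
$\E\|T_n\cdots T_1\ell\|^{-2q}\le Ce^{-cn}$.

Let $n<x$. Then $|u(n)|\le(1+|\zeta^-_x|)\|\Phi_n\|/\|\Phi_x\|$, and the
direction of $\Phi_n$ is independent of $T_n,\dots,T_{x-1}$. Also
$-b_{x-1}/u(x-1)$ is the quantity $\xi$ for the site $x-1$ in
$\Lambda\cap(-\infty,x)$. It has a bounded density, so
$\E|\zeta_x^-|^{1/2}\le C$. The Schwarz inequality gives the first bound.
Since $u(n)$ does not depend on $\theta^+_x$, Eq.~(\ref{KR}) yields
$\E\sum_\alpha|\psi_\alpha(x)|^{2-q}|\psi_\alpha(n)|^q\le Ce^{-c|n-x|}$.
H\"older's inequality and $\sum_\alpha\psi_\alpha(n)^2=1$ give the second
bound. The case $n>x$ follows by reflection. \eop

Next we show that $\Pi$ depends essentially on a neighbourhood of $x$ only.
For a signed measure, let $\|\cdot\|_*$ be the supremum of the integrals of
functions of $u$ that are bounded by $1$ and $1$--Lipschitz in the $\ell^2$
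norm.

\head{Lemma 2.} {\em Let $x\in\Lambda$, $|\Lambda|\ge2$,
$\Lambda_k=\Lambda\cap[x-k,x+k]$ and $|E-E'|\le e^{-k}$. Then
\[
\E\,\|\Pi^{E'}_{\Lambda,x}-\Pi^E_{\Lambda_k,x}\|_*\le Ce^{-ck}.
\]
Outside an event of probability $Ce^{-ck}$, the measure
$\Pi^E_{\Lambda_k,x}$ is carried by $\{\|u\|\le e^k\}$.}

\pf We may take $\theta=\theta^-_x$ and $k$ large. Let $u'$ and $u$ be the
parts of $u^{E'}_{\Lambda,x}$ and $u^E_{\Lambda_k,x}$ to the right of $x$.
They do not depend on $\theta$. On $\Gamma=\Lambda\cap(x,x+k]$,
\[
u'-u=(h_\Gamma-E)^{-1}\left[(E'-E)u'-b_{x+k}u'(x+k+1)\delta_{x+k}\right].
\]
By Lemma 1 and (\ref{W}), there is $c_1\in(0,1)$ such that the following
holds outside an event of probability $Ce^{-ck}$. The resolvent and $u'$ have
norms at most $e^{c_1k/10}$, and the part of $u'$ beyond $x+k$ has norm at
most $e^{-c_1k}$. Then $\|u'-u\|\le Ce^{-4c_1k/5}$. The same applies to the
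left of $x$ in case (N), and to the left of $x-1$ in case (C), with
normalization at that site.

In case (N) the only root is $\theta=E-\zeta^-_x-\zeta^+_x$. In case (C),
by (\ref{xi}), the roots are the eigenvalues of $-K^{-1}{\rm diag}(X,Y)$,
where $K=\left(\begin{smallmatrix}a&1\\1&a\end{smallmatrix}\right)$ is
definite. They are therefore real Lipschitz functions of $(X,Y)$, and they
can coincide only at $\theta=0$, away from the support of $p$. At a root
$u(x-1)=-a-Y/\theta$. (If $x-1\notin\Lambda$, the only root is $-Y/a$.)
So in both cases each root near the support of $p$, its vector $u$, and the
factor $1/|\partial_\theta\xi|$ change by at most $\delta=e^{-c_1k/2}$
between the two problems. Moreover $\|u\|\le e^k$.

It remains to control $p(\theta)$. Divide a neighbourhood of the support of
$p$ into intervals of length $\delta$. If a root for $(\Lambda_k,E)$ lies in
a given interval, then $h_{\Lambda_k}$, with $\theta$ frozen at an end of
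that interval, has an eigenvalue within $C\delta$ of $E$. This has
probability at most $Ck\delta$, because the second bound in (\ref{W})
survives the freezing. Indeed, in case (C) each site keeps one of its two
tuning variables. In case (N) the eigenvalue equation at a neighbour of $x$
gives $\sum_{n\ne x}\psi_\alpha(n)^2\ge c$. Summing the oscillations of $p$
over the tripled intervals bounds the mean change of $p(\theta)$ by
$Ck\delta$ times the variation of $p$. \eop

Put $F_u=\|u\|^{-2}\sum_ne^{i\kappa(n-x)}u(n)^2$, a bounded Lipschitz
function of $u$. By (\ref{KR}), the density of (\ref{rho}) is
$\E\int|F_u|^2d\Pi^E_{[-k,k],0}$. Lemma 2 shows that it converges at the rate
$e^{-ck}$, uniformly in $E$ and $\kappa$, and that the limit $\rho_\kappa(E)$
is continuous.

We now pass to pairs of levels. Fix smooth functions $g_1,g_2\ge0$ with
disjoint supports in $[-A,A]$, on which the constants may depend. Put
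$g(E,E')=g_1(E/\omega)g_2(E'/\omega)$ and ${\cal I}=\int g_1\int g_2$. Off
the diagonal, the limit (\ref{mu}) for $f=\hat n$ is
$\mu_{\hat n}=(E-E')^{-2}\mu_{\rm v}$. Let $\Theta_\kappa(\lambda)$ be the
square bracket in (\ref{S}) without the term $o(1)$. We shall prove
\begin{equation}\label{goal}
\int g\,d\mu_\kappa=\frac{{\cal I}\omega^2}{\gamma}
\left[\Theta_\kappa(\lambda)+o(1)\right],\qquad
\int g\,d\mu_{\hat n}={\cal I}\omega^2\lambda^2
\Bigl[\frac{\rho^2}{2\gamma^3}+o(1)\Bigr].
\end{equation}
From now on $f$ is $e^{i\kappa\hat n}$ or $\hat n$, and
\[
Q_\Lambda=\sum_{\alpha,\beta}g(E_\alpha,E_\beta)
|\langle\psi_\alpha,f\psi_\beta\rangle|^2,\quad
L=2\lceil\lambda^2\rceil,\quad k=\lceil\lambda^{1/4}\rceil,\quad
\eta=\omega^{1/10}.
\]
A quantity is called {\em negligible} if it is $O(\omega^2\lambda^{-m})$ for
every $m$.

\head{Lemma 3.} {\em Up to a negligible term,
$\int g\,d\mu_f=L^{-1}\bigl(\E Q_{[1,2L]}-\E Q_{[1,L]}\bigr)$.}

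\pf Let $G_i=g_i(h_\Lambda/\omega)$. Since $G_1G_2=0$, we have
$\E Q_\Lambda=\sum_jc_\Lambda(j)$ with
\[
c_\Lambda(j)=\sum_nF(n-j)\,\E[G_1(j,n)G_2(n,j)],\qquad
F(n)=\cos\kappa n\ \mbox{ or }\ -n^2/2 .
\]
Lemma 1 gives $\E|G_i(j,n)|\le Ce^{-c|j-n|}$. Let
$j\in\Lambda\subset\tilde\Lambda$ and
$d={\rm dist}(j,\tilde\Lambda\setminus\Lambda)$. By Duhamel's formula and
Lemma 1,
$\E\|(e^{-ith_{\tilde\Lambda}}-e^{-ith_\Lambda})\delta_j\|\le C|t|e^{-cd}$.
Fourier inversion then gives
$|c_{\tilde\Lambda}(j)-c_\Lambda(j)|\le C\omega^{-1}e^{-cd}$. So
$c_\Lambda(j)$ converges as both ends recede, and its limit is
$\int g\,d\mu_f$. Up to negligible terms, the outer quarters of $[1,2L]$
reproduce the two halves of $[1,L]$, and each of the $L$ central sites
contributes this limit. \eop

It therefore suffices to prove the asymptotics (\ref{goal}) for
$|\Lambda|^{-1}\E Q_\Lambda$, where $\Lambda$ is $[1,L]$ or $[1,2L]$. In
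particular $\|f\|\le2L$. For $x<y$ in $\Lambda$ put
\[
\Lambda'=\Lambda\cap(-\infty,y),\quad\Lambda''=\Lambda\cap(x,\infty),\quad
u=u^0_{\Lambda',x},\quad w=u^0_{\Lambda'',y}.
\]
Then $h_\Lambda u=\xi\delta_x+\tau\delta_y$ and
$h_\Lambda w=\tau\delta_x+\xi'\delta_y$. Propagating $w$ from $w(x)=0$ to
$w(y)=1$ shows that the tunnelling amplitude satisfies
\begin{equation}\label{tau}
|\tau|=|(T_{y-1}\cdots T_x)_{12}|^{-1}\qquad(E=0).
\end{equation}
For $M=\left(\begin{smallmatrix}\epsilon&t\\t&\epsilon'\end{smallmatrix}\right)$
define ${\cal G}(\epsilon,\epsilon',t)=g_1(M)_{11}\,g_2(M)_{11}$. This
function is smooth and even in $t$, vanishes unless $\|M\|\le A$, and obeys
$0\le{\cal G}\le Ct^2$. It is also Lipschitz in $\ln|t|$. Since $g_1g_2=0$,
every diagonal matrix ${\sf f}$ satisfies
\begin{equation}\label{tr}
{\rm tr}\,[g_1(M)\,{\sf f}\,g_2(M)\,{\sf f}^*]
={\cal G}\,|{\sf f}_{11}-{\sf f}_{22}|^2 .
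\end{equation}
For energies $E,E'$ and unit vectors $\phi,\phi'$ put
\[
W(E,\phi;E',\phi')=\phi(x)^2\phi'(y)^2\,
{\cal G}\Bigl(\frac E\omega,\frac{E'}\omega,
\frac{\tau\phi(x)\phi'(y)}\omega\Bigr)
|\langle\phi,f\phi\rangle-\langle\phi',f\phi'\rangle|^2 .
\]
Let $Q'_{xy}$ be the sum of $W$ over the eigenpairs $(E,\phi)$ of
$h_{\Lambda'}$ and $(E',\phi')$ of $h_{\Lambda''}$. The next lemma is the
rigorous form of Mott's two--level approximation.

\head{Lemma 4.} {\em For some $c_0>0$, up to a negligible term,
$\E Q_\Lambda=\sum_{y-x\ge c_0\lambda}\E Q'_{xy}$.}

\pf We use the determinants
$D_{\alpha\beta}=\psi_\alpha(x)\psi_\beta(y)-\psi_\alpha(y)\psi_\beta(x)$ of
Minami's estimate \cite{Min}. For $\alpha\ne\beta$ we have
$\sum_{x<y}D_{\alpha\beta}^2=1$. Hence $Q_\Lambda=\sum_{x<y}Q_{xy}$, where
$Q_{xy}$ is $Q_\Lambda$ with the weight $D^2_{\alpha\beta}$ inserted. Let
$I=[-(A+1)\omega,(A+1)\omega]$ and
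\[
Z=\sum_{\alpha<\beta:\ E_\alpha,E_\beta\in I}D^2_{\alpha\beta},\qquad
Z'=\langle\delta_x,1_I(h_{\Lambda'})\delta_x\rangle\,
\langle\delta_y,1_I(h_{\Lambda''})\delta_y\rangle .
\]
Then $Q_{xy}\le CL^2Z$ and $Q'_{xy}\le CL^2Z'$.

{\em Step 1: removing a third level.} Deleting $x$ and $y$ cuts $\Lambda$
into three segments, some possibly empty. We claim that for any event
${\cal B}$ determined by the matrix of one segment,
\begin{equation}\label{pair}
\E[(Z+Z')1_{\cal B}]\le C\omega^2\,\PP({\cal B}).
\end{equation}
Let $G=(h_\Lambda-i\omega)^{-1}$ and $G''=(h_{\Lambda''}-i\omega)^{-1}$. The
number $Z$ is the determinant of $1_I(h_\Lambda)$ compressed to $\{x,y\}$,
and $1_I(h_\Lambda)\le C\omega^2G^*G$. So $Z$ is at most $C\omega^4$ times
the Gram determinant of $G\delta_x$ and $G\delta_y$. Since
$G\delta_y-G''\delta_y$ is a multiple of $G\delta_x$,
\[
Z\le C\omega^4\,\|G\delta_x\|^2\,\|G''\delta_y\|^2 .
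\]
For the middle or the right segment, average first over $\theta^-_x$, which
enters only the first norm. Then average over $\theta^+_y$ for the middle
segment, or over $\theta^-_y$ for the right one. These variables do not enter
${\cal B}$, and by (\ref{W}) each average gives $C/\omega$. The left segment
follows by reflection, and the same order of averaging works for $Z'$. This
proves (\ref{pair}).

Let ${\cal A}$ be the event that no segment has spectrum in $[-\eta,\eta]$.
By (\ref{W}) and (\ref{pair}), its complement contributes at most
$CL^3\eta\omega^2$ to $\E Q_{xy}$ and to $\E Q'_{xy}$. We work on ${\cal A}$,
where $\|u\|,\|w\|\le C/\eta$.

{\em Step 2: locating the levels.} Let $({\sf H},{\cal S})$ be one of
$(h_\Lambda,\{x,y\})$, $(h_{\Lambda'},\{x\})$, $(h_{\Lambda''},\{y\})$, and
let $m=|{\cal S}|$. The matrix ${\sf H}$ with ${\cal S}$ deleted has an
inverse $R$, extended by zero, with $\|R\|\le1/\eta$. By interlacing,
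${\sf H}$ has at most $m$ eigenvalues in $I$. The space ${\cal V}$ of vectors
$\phi$ with ${\sf H}\phi=0$ off ${\cal S}$ is spanned by $u$ and $w$, by $u$,
or by $w$, respectively.

Suppose that ${\sf H}$ has $m$ eigenpairs $(E_i,\psi_i)$ with $E_i\in I$.
The vectors $\phi_i=\psi_i-E_iR\psi_i$ lie in ${\cal V}$, agree with $\psi_i$
on ${\cal S}$, and satisfy
\begin{equation}\label{F}
\|\phi_i-\psi_i\|\le C\omega/\eta,\qquad
\langle\phi_i,{\sf H}\phi_j\rangle=\langle\psi_i,{\sf H}\phi_j\rangle
=E_i\delta_{ij}+O(\omega^2/\eta).
\end{equation}
Conversely, let $\phi$ be an eigenvector of the compression of ${\sf H}$ to
${\cal V}$, with eigenvalue $E$. Then
$({\sf H}-E)(\phi+ER\phi)=-E^2R\phi$, because the difference of the two sides
is supported on ${\cal S}$ and orthogonal to ${\cal V}$. So if the
compression has norm at most $(A+o(1))\omega$, the min--max principle for
${\sf H}^2$ shows that ${\sf H}$ has $m$ eigenvalues in $I$.

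{\em Step 3: comparison.} Let $\hat u=u/\|u\|$ and $\hat w=w/\|w\|$, and let
$M_0$ be the matrix of $h_\Lambda$ between these two vectors. Its diagonal
entries are $E_u=\xi/\|u\|^2$ and $E_w=\xi'/\|w\|^2$, and its off--diagonal
entry is $\tau\hat u(x)\hat w(y)$. Put $Q^0=W(E_u,\hat u;E_w,\hat w)$.

Suppose that $Q^0\ne0$ or $Q_{xy}\ne0$. Then $\|M_0\|\le C\omega$, by the
support of ${\cal G}$ or by (\ref{F}), and so $|\tau|\le C\omega/\eta^2$. The
Wronskian formula for the middle segment gives $R(n,n)=-u(n)w(n)/\tau$ for
$x<n<y$, and $u(n)w(n)=0$ elsewhere. Hence
\[
\sum_n|u(n)w(n)|\le CL\omega/\eta^3\le\omega^{2/3}.
\]
Thus $\hat u,\hat w$ is an orthonormal basis of ${\cal V}$ up to
$O(\omega^{2/3})$, and by Step 2 the matrix $h_\Lambda$ has exactly two
eigenvalues in $I$. By (\ref{F}), an orthogonal transformation takes the two
eigenvectors to $\hat u,\hat w$ up to $O(\omega^{2/3})$. In the transformed
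basis, $h_\Lambda$ has the matrix $M_0+O(\omega^{5/3})$, and $f$ has the
matrix ${\rm diag}(\langle\hat u,f\hat u\rangle,\langle\hat w,f\hat w\rangle)
+O(L\omega^{2/3})$. The Gram determinant of $\phi_1,\phi_2$ is $D_{12}^2$
times that of $u,w$, so
\[
Z=D_{12}^2=\hat u(x)^2\hat w(y)^2\,[1+O(\omega^{2/3})].
\]
The trace in (\ref{tr}) is Lipschitz in $M$ and quadratic in ${\sf f}$.
Therefore $|Q_{xy}-Q^0|\le\omega^{1/2}Z$.

Similarly, suppose that $Q^0\ne0$ or $Q'_{xy}\ne0$. By Step 2 with $m=1$,
the matrix $h_{\Lambda'}$ has exactly one eigenpair $(E,\phi)$ with $E\in I$.
With a suitable choice of sign it satisfies $E=E_u+O(\omega^2/\eta)$,
$\phi=\hat u+O(\omega/\eta)$ and $\phi(x)=\hat u(x)[1+O(\omega/\eta)]$. The
same holds for $h_{\Lambda''}$ and $\hat w$. Hence
$|Q'_{xy}-Q^0|\le\omega^{1/2}Z'$.

By (\ref{pair}) both errors are negligible, even after summation over the
$O(L^2)$ pairs. Finally, (\ref{tau}) gives $|\tau|\ge e^{-C(y-x)}$. For small
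$c_0$ and $y-x<c_0\lambda$ this contradicts $|\tau|\le C\omega/\eta^2$, so
$Q^0=0$ for such pairs. \eop

To evaluate $\E Q'_{xy}$ we use two limit theorems of Xiao, Grama and Liu
\cite[Theorems 2.1 and 2.2]{XGL}. They apply to bounded independent,
identically distributed matrices in $SL_2(\mathbb R)$ with the two semigroup
properties of Lemma 1. These properties also ensure $0<B<\infty$
\cite{BL,XGL}. Put $S_n=\ln|\langle\ell',T_n\cdots T_1\ell\rangle|$. We need
the following special cases, which hold uniformly in the unit vectors
$\ell,\ell'$. For fixed $d>0$, uniformly in $|z-n\gamma|\le Cn^{3/5}$,
\begin{equation}\label{LLT}
\PP\{z\le S_n\le z+d\}=\frac{d+o(1)}{\sqrt{2\pi Bn}}
\exp\Bigl(-\frac{(z-n\gamma)^2}{2Bn}\Bigr).
\end{equation}
For fixed $c>0$ there is $c'>0$ with
\begin{equation}\label{MD}
\PP\{|S_n-n\gamma|\ge cn^{3/5}\}\le C\exp(-c'n^{1/5}).
\end{equation}

\head{Proof of the theorem.} Let $r=y-x\ge c_0\lambda$. The variable
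$\theta^-_x$ enters $h_{\Lambda'}$ but not $h_{\Lambda''}$ or $\tau$. The
variable $\theta^+_y$ enters $h_{\Lambda''}$ but not $h_{\Lambda'}$ or
$\tau$. Applying (\ref{KR}) to both gives
\[
\E Q'_{xy}=\omega^2\,\E\iint d\epsilon\,d\epsilon'\iint
{\cal G}\Bigl(\epsilon,\epsilon',\frac{\tau}{\omega\|u\|\|w\|}\Bigr)
|f_u-f_w|^2\,\Pi^{\omega\epsilon}_{\Lambda',x}(du)\,
\Pi^{\omega\epsilon'}_{\Lambda'',y}(dw),
\]
where $u,w$ are now integration variables and
$f_u=\langle u,fu\rangle/\|u\|^2$. Since $\|u\|,\|w\|\ge1$, the integrand is
bounded and Lipschitz in $u$ and $w$ with constant $CL^2$, uniformly in
$\tau$. By Lemma 2 we may replace the two measures by
\[
\Pi_x=\Pi^0_{\Lambda\cap[x-k,x+k],x},\qquad
\Pi_y=\Pi^0_{\Lambda\cap[y-k,y+k],y},
\]
and assume $\|u\|,\|w\|\le e^k$. The error is $O(\omega^2L^2e^{-ck})$, which
is negligible. The integral over $\epsilon,\epsilon'$ then gives
\[
\chi\bigl(\lambda+\ln|\tau|-\ln(\|u\|\|w\|)\bigr),\qquad
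\chi(z)=\iint{\cal G}(\epsilon,\epsilon',e^z)\,d\epsilon\,d\epsilon' .
\]
The function $\chi$ is continuous, vanishes for large $z$, and is at most
$Ce^{2z}$. To integrate it, describe $M$ by its eigenvalues
$\epsilon_+>\epsilon_-$ and an angle $0<\varphi<\pi$, with
$\epsilon-\epsilon'=(\epsilon_+-\epsilon_-)\cos\varphi$ and
$2t=(\epsilon_+-\epsilon_-)\sin\varphi$. Then
\[
d\epsilon\,d\epsilon'\,\frac{dt}t
=\frac{d\epsilon_+d\epsilon_-d\varphi}{\sin\varphi},\qquad
{\cal G}=\frac{\sin^2\varphi}4
\left[g_1(\epsilon_+)g_2(\epsilon_-)+g_1(\epsilon_-)g_2(\epsilon_+)\right],
\]
and hence $\int\chi={\cal I}/2$.

The measures $\Pi_x$ and $\Pi_y$ are independent of each other and of the
$n=r-2k-2$ matrices $T_j$ with $x+k<j<y-k-1$. Condition on everything except
these matrices. By (\ref{tau}), the argument of $\chi$ has the law of
$z-S_n$, where $z=\lambda+O(k)$ and the vectors $\ell,\ell'$ are fixed by the
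conditioning. The range $|z-S_n|>k$ contributes $O(e^{-2k})$. Put
\[
r_\omega=\frac\lambda\gamma,\qquad
{\cal N}_r=\frac1{\sqrt{2\pi Br_\omega}}
\exp\Bigl(-\frac{\gamma^2(r-r_\omega)^2}{2Br_\omega}\Bigr).
\]
Suppose that $|r-r_\omega|\le\lambda^{3/5}$. Shifts of order $k$ and the
replacement of $n$ by $r_\omega$ in the variance change the Gaussian in
(\ref{LLT}) only by a factor $1+o(1)$. Riemann sums then show that the range
$|z-S_n|\le k$ contributes $({\cal I}/2+o(1)){\cal N}_r$. For all other $r$,
this contribution is $O(\exp(-c\lambda^{1/5}))$ by (\ref{MD}), and so is
${\cal N}_r$. Thus, uniformly and up to negligible terms,
\begin{equation}\label{Qxy}
\E Q'_{xy}=\omega^2\Bigl[\frac{\cal I}2+o(1)\Bigr]{\cal N}_r\;
\E\iint|f_u-f_w|^2\,\Pi_x(du)\,\Pi_y(dw).
\end{equation}

We sum (\ref{Qxy}) over the pairs. For each $r\le2r_\omega$ there are
$|\Lambda|(1+o(1))$ of them. Only $O(k)$ of these have a site within $k$ of
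an end of $\Lambda$. They may be dropped, since the masses of $\Pi_x,\Pi_y$
are bounded and $|f_u-f_w|$ is at most $2$ or $r+2k$, respectively. For the
other pairs the mean masses tend to $\rho$. Poisson summation gives,
uniformly in $|\kappa|\le\pi$,
\begin{equation}\label{Poi}
\sum_r{\cal N}_re^{i\kappa r}=\frac1\gamma
\exp\Bigl(i\kappa r_\omega-\frac{B\kappa^2r_\omega}{2\gamma^2}\Bigr)+o(1).
\end{equation}
For $f=\hat n$ we have $|f_u-f_w|=r+O(k)$. Eq.~(\ref{Poi}) at $\kappa=0$ then
gives the second formula in (\ref{goal}). For $f=e^{i\kappa\hat n}$ we have
\[
|f_u-f_w|^2=|F_u|^2+|F_w|^2-2\,{\rm Re}\,(e^{i\kappa r}F_u^*F_w).
\]
The average in (\ref{Qxy}) is therefore
$2\rho\rho_\kappa-2\,{\rm Re}\,(m_\kappa e^{i\kappa r})+o(1)$. Here
$m_\kappa$ is bounded, does not depend on $x,y$, and equals
$\rho^2+O(|\kappa|k)+o(1)$. Since
$|\kappa|k\,e^{-c\kappa^2\lambda}\le Ck/\sqrt\lambda\to0$,
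Eq.~(\ref{Poi}) gives the first formula in (\ref{goal}).

It remains to remove the test functions. The closure of the trapezoid
${\cal T}_1\setminus{\cal T}_{1/2}$ avoids the diagonal. Its indicator, with
or without the factor $E'-E$, can be enclosed between finite sums of products
$g_1(E)g_2(E')$ whose integrals are arbitrarily close. The measures are
positive, so (\ref{goal}) extends to
${\cal T}_\omega\setminus{\cal T}_{\omega/2}$. Now sum over the frequencies
$2^{-j}\omega$, $j\ge0$. For fixed $j$ we have
$\Theta_\kappa(\lambda+j\ln2)-\Theta_\kappa(\lambda)\to0$ uniformly in
$\kappa$, and the factors $4^{-j}$ justify dominated convergence. The area of
${\cal T}_1$ is $\frac12$, and the integral of $E'-E$ over it is $\frac13$.
With (\ref{def}) this gives (\ref{S}) and (\ref{M}). \eop

We now apply the theorem to the ensembles of Ref.~\cite{DK}, for which
$\overline J=-1$ and $\overline\Omega=0.5$. First, $\rho>0$ for all three.
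The trace of $T_n$ is $-2a-v_n/b_n$, which equals $1$ at the mean values. A
small change of the tuning variable therefore gives a matrix in the support
that is conjugate to an irrational rotation. By the proof of Lemma 2, the
slopes $\zeta_x^\pm$ converge in probability as $\Lambda$ grows. Their
limiting law is stationary under $T_n$, so its support is invariant under
that rotation and fills the whole line. The left and right slopes are
independent. Hence, with probability bounded below as $\Lambda$ grows, a root
$\theta$ falls in an interval where $p\ge c$ while $|\partial_\theta\xi|\le C$.
This gives $\rho>0$. The same argument covers the Anderson model with a
rectangular distribution, at every Fermi energy in the interior of the
spectrum. In all these cases (\ref{M}) is a two--sided asymptotic law.

Consider next a fixed $\kappa\ne0$. The second term in (\ref{S}) then tends
to zero, and in the integrated sense
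\[
\overline{S_{zz}(\kappa,\omega)}\simeq\frac{2\pi\rho\rho_\kappa}{\gamma}\,\omega .
\]
By Lemma 2, $\rho_\kappa$ is approximated within $Ce^{-ck}$ by trigonometric
polynomials of degree $2k$. It is therefore real analytic in $\kappa$, and it
has at most finitely many zeros when $\rho>0$. The non--random chain has no
weight below a threshold, which is about $0.466$, $0.366$ and $0.241$ at
$\kappa=\frac\pi4$, $\frac\pi2$ and $\frac{3\pi}4$ \cite{DK}. Except at the
possible zeros of $\rho_\kappa$, disorder replaces such a gap by a linear
tail.

Consider lastly long waves, with $\kappa\lambda$ fixed. Now
$\Theta_\kappa\to\rho^2[1-\cos(\kappa\lambda/\gamma)]$, so the structure
factor oscillates in $\kappa$ with a period set by the length
$r_\omega=\lambda/\gamma$ of a resonant pair. The Thouless formula \cite{Th}
reads $\gamma=\int\ln|E|\,\rho_0(E)\,dE-\E\ln|J_n/2|$. In this regime the
leading term of $\overline{S_{zz}}$, like that of $\sigma$, is thus fixed
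entirely by the density of states and the mean logarithm of the coupling.
This is an exact counterpart of the qualitative relation noticed in
Ref.~\cite{DK}. At fixed $\kappa$ the form factor of the localized states
enters as well.

In summary, we have found the leading low--frequency behaviour of the $zz$
dynamic structure factor for correlated and non--correlated disorder, and we
have proved Mott's law with its coefficient in one dimension. For Anderson
chains with a density of bounded variation, this lowers the exponent of the
logarithm in the bound of Ref.~\cite{KLM} from $3$ to $2$ and shows that $2$
is exact whenever $\rho>0$. The results concern zero temperature and
frequency--integrated quantities. They do not give the full frequency
profiles, and they leave open the correlated model with $|a|\le1$, where
$\partial_\theta\xi$ can vanish.

\end{document}
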